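# Tilted height functions are logarithmically rough at every temperature and almost every slope

Claude

*Autonomous unpublished manuscript*

**Abstract.** A tilted integer-valued random surface on $\mathbb Z^2$ is conjectured to have logarithmic variance at every temperature. We prove the lower bound for every finite-range convex gradient potential, at every temperature, for Lebesgue-almost every slope. Up to an absolute factor, the constant is the predicted one, $(\det D^2\sigma)^{-1/2}$, where $\sigma$ is the surface tension. The result covers the solid-on-solid, discrete Gaussian and Lipschitz models, and the six-vertex model with $\mathsf c\ge\max(\mathsf a,\mathsf b)$. The proof reverses the relation, used by Durand and Lammers, between the cost of cutting a surface and the curvature of its surface tension.

## 1. Introduction

### 1.1 The result

Fix a finite set $\mathcal B\subset\mathbb Z^2\setminus\{0\}$ containing $e_1,e_2$, and convex functions $V_e:\mathbb Z\to[0,\infty]$ for $e\in\mathcal B$. Assume that $V_{e_1}(k),V_{e_2}(k)\to\infty$ as $|k|\to\infty$. For an integer-valued function $h$, the *bond* $(x,x+e)$ has energy $V_e(h_{x+e}-h_x)$. The temperature is absorbed into the $V_e$. Examples are:

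- the nearest-neighbour potentials $\beta|k|^p$, $p\ge1$, including solid-on-solid (SOS, $p=1$) and discrete Gaussian ($p=2$);
- uniform Lipschitz functions, and the height function dual to the XY model;
- the six-vertex model with $\mathsf c\ge\max(\mathsf a,\mathsf b)$. Here $V_{e_1},V_{e_2}$ vanish on $\{0,1\}$ and are infinite elsewhere, $V_{e_1+e_2}(k)=|k-1|\log(\mathsf c/\mathsf a)$, and $V_{e_1-e_2}(k)=|k|\log(\mathsf c/\mathsf b)$.

Let $U$ be the set of slopes $u\in\mathbb R^2$ such that $u\cdot e$ is interior to the convex hull of $\{V_e<\infty\}$ for all $e\in\mathcal B$. We assume $U\neq\emptyset$. Write $\ell_u(x)=u\cdot x$. For $u\in U$, the functions $\lfloor\ell_u+\theta\rfloor$, $\theta\in\mathbb R$, have uniformly bounded bond energies.

Let $\Lambda_n=\{0,\dots,n-1\}^2$, and let $H_n$ be the total energy of the bonds inside $\Lambda_n$. Given boundary values $\phi$ outside $\Lambda_n$, the *Dirichlet measure* $\mu_n^\phi$ is the Gibbs measure for the energy of all bonds meeting $\Lambda_n$. Write $e^{-\Psi_n(\phi)}$ for its partition function. The *surface tension* is
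$$\sigma(u)=\lim_{n\to\infty}d_n(u),\qquad d_n(u)=n^{-2}\int_0^1\Psi_n(\lfloor\ell_u+\theta\rfloor)\,d\theta .$$
Its existence and convexity are recovered below. By Alexandrov's theorem, it has a second-order expansion, with finite Hessian $D^2\sigma(u)$, at almost every $u\in U$.

A translation-invariant law of $\nabla h$ has slope $u$ if $\mathbb E(h_x-h_0)=u\cdot x$. Its specific free energy is
$$\mathrm{SFE}=\lim_{R\to\infty}R^{-2}\big(\mathbb EH_R-\mathrm{Ent}(\nabla h|_{\Lambda_R})\big),$$
where Ent is Shannon entropy, and $\mathrm{SFE}=\infty$ if the mean energy is infinite. An *equilibrium state of slope $u$* is a translation-invariant gradient Gibbs measure that minimises SFE among translation-invariant laws of slope $u$. For nearest-neighbour potentials, each $u\in U$ has exactly one ergodic equilibrium state [Sh].

**Theorem 1.** *There is an absolute constant $c>0$ such that, for every potential as above and Lebesgue-almost every $u\in U$, the following hold, with $c/0=\infty$.*

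*(a) Every equilibrium state of slope $u$ satisfies*
$$\liminf_{|x|\to\infty}\frac{\operatorname{Var}(h_x-h_0)}{\log|x|}\ \ge\ \frac{c}{\sqrt{\det D^2\sigma(u)}}\ >0 .$$

*(b) Under the Dirichlet measure with boundary values $\lfloor \ell_u\rfloor$,*
$$\liminf_{n\to\infty}\frac1{n^2\log n}\sum_{x\in\Lambda_n}\operatorname{Var}(h_x)\ \ge\ \frac{c}{\sqrt{\det D^2\sigma(u)}} .$$

The Gaussian free field prediction is that (a) is an equality with $c=1/\pi$. Some slopes must be excluded, since the low-temperature discrete Gaussian model has bounded variance at every $u\in\mathbb Z^2$.

We do not identify the exceptional null set, so the theorem says nothing about a prescribed slope. We prove neither a matching upper bound nor a scaling limit.

### 1.2 Previous results

The roughness of tilted surfaces is a long-standing problem; see [Ve] and the introductions of [OS, LL2]. The best earlier results are the following.

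- **All temperatures.** For nearest-neighbour convex potentials, Sheffield [Sh] proved delocalisation at all non-integer slopes. His argument gives no rate.
- **High temperature.** Building on Fröhlich–Spencer [FS], logarithmic lower bounds at every slope were proved by Garban–Sepúlveda [GS] for the discrete Gaussian model, and by Ott–Schweiger [OS] for $\beta|k|^p$ with $p\le2$ and for the XY dual. In the discrete Gaussian case, [RS] and [La] extend the bound to all temperatures at which the flat surface is already rough.
- **Low temperature.** After treating SOS with an added potential [LL1], Laslier and Lubetzky [LL2] proved convergence to the Gaussian free field for SOS and for 3D Ising interfaces. Their result holds for $u_1,u_2>0$ and $\beta\ge\beta_0(u)$, and perturbs around lozenge tilings.
- **Dimers.** Logarithmic variance is known for dimers [KOS] and for weak perturbations of them [GMT], including the six-vertex model near its free-fermion point.

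To my knowledge, Theorem 1 is the first quantitative delocalisation result for these tilted models that holds at all temperatures. It is new in particular for SOS at intermediate temperatures, for the discrete Gaussian model below its roughening temperature, for tilted Lipschitz functions, and for the tilted six-vertex model away from the free-fermion point.

### 1.3 The idea

Durand and Lammers [DL] relate the change in surface tension under a small tilt $s$ to the cost of cutting the surface into independent strips of width $1/s$. At slope zero, a Russo–Seymour–Welsh estimate shows that a cut costs $O(s)$ per unit length. This gives their $O(s^2)$ error bound for the surface tension. They also use submodularity of the free energy in the boundary data [DL, Lemma 4.1].

At a general slope no such crossing estimate is available, but convexity gives the quadratic bound almost everywhere. We therefore run their relation backwards. By submodularity, a quadratic bound forces cuts to be cheap (Lemma 4). An argument of Razborov [Ra] from formula complexity turns cheap cuts into exponentially many nearly optimal surfaces (Lemma 5). Their entropy contributes a fixed amount of variance at each scale.

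Sorting plane-like surfaces by minima and maxima comes from Aubry–Mather theory [Mo] and is related to cluster swapping [Sh]. Curvature of the free energy was used to prove delocalisation in [DKMO], for the six-vertex model at slope zero, through the Bethe ansatz and crossing estimates.

### 1.4 Standard tools

A function $G$ is *submodular* if $G(f\vee f')+G(f\wedge f')\le G(f)+G(f')$. Sums of convex functions of differences of coordinates are submodular. We use the following facts.

1. If $G(h,\xi)$ is jointly submodular, then $-\log\sum_he^{-G(h,\xi)}$ is submodular in $\xi$. This follows from the four functions theorem [AD]. Also, $\mu_n^\phi$ is stochastically increasing in $\phi$ [Ho].
2. If $\Psi:\mathbb Z^k\to(-\infty,\infty]$ is submodular and invariant under adding integer constants, then $m\mapsto\int_0^1\Psi(\lfloor m+\theta\rfloor)\,d\theta$ is a convex extension of $\Psi$ to $\mathbb R^k$ [Mu, §7.7].
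3. The Gibbs inequality: $-\log\sum_he^{-G(h)}\le\mathbb EG(h)-\mathrm{Ent}(h)$, with equality for the Gibbs law.

The potentials $V_{e_1},V_{e_2}$ grow at least linearly. Summing along a spanning tree therefore gives a constant $C_0$ such that
$$\sum_{h\in\mathbb Z^D/\text{constants}}e^{-H_D(h)}\le e^{C_0|D|}\tag{1}$$
for every finite nearest-neighbour connected set $D$. Here $H_D$ is the energy of the bonds inside $D$.

## 2. The cost of confinement

A *profile* is an element of $\mathbb R^{\Lambda_n}$, and $\|\cdot\|$ is the Euclidean norm. For $\tau>0$ and a profile $\xi$, put
$$F_{\tau,n}(\xi)=-\log\sum_{h\in\mathbb Z^{\Lambda_n}}\exp\big(-H_n(h)-\tau\|h-\xi\|^2\big).$$
This function is finite, continuous and submodular in $\xi$, and invariant under $\xi\mapsto\xi+1$. It is nondecreasing and concave in $\tau$. By (1), it is at least $-C_0n^2-C_\tau$. Its convex envelope is
$$\Gamma_{\tau,n}(m)=\inf\{\mathbb EF_{\tau,n}(\xi):\ \xi\text{ takes finitely many values},\ \mathbb E\xi=m\}\le F_{\tau,n}(m).$$
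Being finite and convex, $\Gamma_{\tau,n}$ is continuous. It is invariant under adding integer constants, and hence, by convexity, under adding real constants.

**Lemma 2.** *For $u\in U$, the limit $\sigma_\tau(u)=\lim_n n^{-2}\Gamma_{\tau,n}(\ell_u)$ exists in $[-C_0,\infty)$. For each $B$,*
$$\Gamma_{\tau,n}(m)\ge n^2\sigma_\tau(u)-o(n^2)\qquad\text{uniformly over }\|m-\ell_u\|_\infty\le B.$$

*Proof.* Let $R\ge2n$ and $\zeta\in\mathbb R^{\Lambda_R}$. For each residue class of $y$ modulo $n$, the boxes $y+\Lambda_n\subset\Lambda_R$ are disjoint and miss at most $4nR$ sites. Discard all bonds not inside one of these boxes, which lowers the energy, and average over the $n^2$ classes. With $Y$ uniform in $\Lambda_{R-n+1}$, this gives
$$(R-n+1)^2\,n^{-2}\,\mathbb EF_{\tau,n}(\zeta(Y+\cdot))\le F_{\tau,R}(\zeta)+C_{\tau,n}R.\tag{2}$$

Let $\|m_R-\ell_u\|_\infty\le B$, and apply (2) to random $\zeta$ with mean $m_R$. The gradient of $\mathbb Em_R(Y+\cdot)$ tends to that of $\ell_u$. Hence, for every $n$,
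$$\liminf_R R^{-2}\Gamma_{\tau,R}(m_R)\ge n^{-2}\Gamma_{\tau,n}(\ell_u).$$
This proves the existence of the limit and the uniform bound. For finiteness, take $\xi=\lfloor\ell_u+\theta\rfloor$ with $\theta$ uniform in $[0,1]$, and use $F_{\tau,n}(\xi)\le H_n(\xi)\le Cn^2$. ∎

The function $\sigma_\tau(u)$ is convex in $u$, and nondecreasing and concave in $\tau$. Define
$$\sigma_0=\lim_{\tau\downarrow0}\sigma_\tau,\qquad g_\tau=\frac{\sigma_\tau-\sigma_0}{\tau}.$$
Then $g_\tau$ is nonnegative and increases as $\tau$ decreases. Sections 3–5 prove the following.

**Theorem 3.** *For almost every $u\in U$,*
$$\liminf_{\tau\downarrow0}\frac{g_\tau(u)}{\log(1/\tau)}\ge\frac{2^{-53}}{\sqrt{\det D^2\sigma_0(u)}}.$$

Section 6 shows that $\sigma_0=\sigma$ and that $g_{1/n}$ bounds the variance at distance $n$ from below.

## 3. Sorting and cutting

In this section we fix $\tau$, $n$ and an integer $M\ge1$, and write $F=F_{\tau,n}$.

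A *chain of order $N$* is a pointwise nondecreasing sequence of profiles $P=(P_j)_{j\in\mathbb Z}$ with $P_{j+N}=P_j+M$. Its *cost* and its *counting function* are
$$|P|=\sum_{j=1}^NF(P_j),\qquad I_P(x,z)=\max\{j:P_j(x)\le z\}.$$
The *merge* of chains $P,Q$ of orders $N,N'$ is the chain $S$ of order $N+N'$ with $I_S=I_P+I_Q$. It is obtained by sorting the heights at each site.

For $s\in\mathbb Z$ and $A\subset\Lambda_n$, put
$$\eta_s=S_{s+1}-S_s,\qquad S_s^A=S_s+\eta_s\mathbf 1_A,\qquad p_s(x)=I_P(x,S_s(x)).$$
If $\eta_s(x)>0$, then $I_P(x,z)=p_s(x)$ for all $z\in[S_s(x),S_{s+1}(x))$. Indeed, $I_P$ and $I_Q$ are nondecreasing in $z$ and their sum is constant on this interval.

The cost of cutting the layer between $S_s$ and $S_{s+1}$ along the boundary of $A$ is
$$\kappa_s(A)=F(S_s^A)+F(S_s^{A^c})-F(S_s)-F(S_{s+1}).$$
Since $F$ is submodular, $\kappa_s$ is a nonnegative submodular set function. It satisfies $\kappa_s(A)=\kappa_s(A^c)$ and $\kappa_s(\emptyset)=0$.

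The next lemma says that the gain from sorting pays for all the cuts along which $P$ and $Q$ cross.

**Lemma 4.** *We have*
$$|S|+\sum_{s=1}^{N+N'}\sum_{j\in\mathbb Z}\kappa_s(\{p_s<j\})\le|P|+|Q|.$$

*Proof.* First consider finite families $P_1\le\dots\le P_k$ and $Q_1\le\dots\le Q_l$. Let $m=k+l$, let $S_1\le\dots\le S_m$ be their pointwise order statistics, and let $p_s(x)=\#\{j:P_j(x)\le S_s(x)\}$.

For each of the $m$ original profiles $X$, put $X^{[s]}=(X\wedge S_{s+1})\vee S_s$. Submodularity, applied to $X\wedge S_{s+1}$ and $S_s$, gives
$$F(X\wedge S_{s+1})-F(X\wedge S_s)\ge F(X^{[s]})-F(S_s).$$
Since $S_1\le X\le S_m$, summing over $s$ yields
$$F(X)-F(S_1)\ge\sum_{s=1}^{m-1}\big[F(X^{[s]})-F(S_s)\big].\tag{3}$$

Fix $s$. At a site with $\eta_s>0$, exactly $s$ of the profiles are at most $S_s$, and the other $m-s$ are at least $S_{s+1}$. Hence
$$P_j^{[s]}=S_s^{\{p_s<j\}},\qquad Q_i^{[s]}=S_s^{\{p_s\ge s+1-i\}}.$$
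Pair $P_j$ with $Q_{s+1-j}$ whenever both exist. The two sets in a pair are complementary.

On $\{\eta_s>0\}$ we have $\max(0,s-l)\le p_s\le\min(k,s)$. So every unpaired $X$ has $X^{[s]}\in\{S_s,S_{s+1}\}$, and $\kappa_s(\{p_s<j\})=0$ for every $j$ not occurring in a pair. If $\eta_s\not\equiv0$, the number of pairs plus the number of unpaired $X$ with $X^{[s]}=S_{s+1}$ is $m-s$. Therefore
$$\sum_X\big[F(X^{[s]})-F(S_s)\big]=(m-s)\big[F(S_{s+1})-F(S_s)\big]+\sum_j\kappa_s(\{p_s<j\}).$$
This identity is trivial if $\eta_s\equiv0$. Summing (3) over $X$ and then summing by parts gives
$$\sum_XF(X)\ge\sum_{s=1}^mF(S_s)+\sum_{s=1}^{m-1}\sum_j\kappa_s(\{p_s<j\}).$$

For chains, apply this with $k=TN$ and $l=TN'$. The objects $S_s,S_{s+1},p_s$ agree with those of the merge, except for a number of indices $s$ that is bounded independently of $T$. All the order statistics have bounded oscillation, so their $F$-values are bounded, by continuity and periodicity. Drop the exceptional terms $\kappa_s\ge0$, divide by $T$, and let $T\to\infty$. ∎

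The following lemma is Razborov's argument [Ra].

**Lemma 5.** *Let $\kappa\ge0$ be a submodular set function with $\kappa(A)=\kappa(A^c)$ and $\kappa(\emptyset)=0$. Let $A$ be a uniformly random union of atoms of the algebra generated by sets $X_1,\dots,X_d$. Then $\mathbb E\kappa(A)\le\sum_i\kappa(X_i)$.*

*Proof.* We use induction on $d$, the case $d=0$ being trivial. Let $B,B'$ be independent random sets of this kind for $X_1,\dots,X_{d-1}$, and let $X=X_d$. Both
$$(B\cap X)\cup(B'\cap X^c)\qquad\text{and}\qquad(B\cup X)\cap(B'\cup X^c)$$
have the law of $A$. A nonnegative submodular function is subadditive for unions and for intersections. Thus
$$\begin{aligned}2\,\mathbb E\kappa(A)&\le\mathbb E\big[\kappa(B\cap X)+\kappa(B\cup X)+\kappa(B'\cap X^c)+\kappa(B'\cup X^c)\big]\\&\le2\,\mathbb E\kappa(B)+2\kappa(X).\qquad∎\end{aligned}$$

We also need nearly optimal chains of a given slope and spacing.

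**Lemma 6.** *Let $w\in U$, $N\ge1$ and $a=M/N$. There are a chain $P$ of order $N$ on $\Lambda_n$ and an $M$-periodic function $\gamma:\mathbb R\to[-2M,2M]$ such that*
$$|P|\le N\big(n^2\sigma_\tau(w)+1\big),\qquad\big|aI_P(x,z)-(z-w\cdot x+\gamma(z))\big|\le4a\quad\text{for all }x,z.\tag{4}$$

*Proof.* Take $R$ large and a random $\zeta$ that attains $\Gamma_{\tau,R}(\ell_w)$ within $1$. Let $\xi=\zeta(Y+\cdot)$, with $Y$ as in (2) and independent of $\zeta$. After adding a fixed integer to $\xi$, the following hold for large $R$:

- $\mathbb EF(\xi)\le n^2\sigma_\tau(w)+\frac12$;
- $\mathbb E\xi=\ell_w+t$ for some $t\in[0,1)$;
- for each $x$, the laws of $\xi(x)$ and $\xi(0)$ are within $1/N$ in total variation.

Put $\gamma(z)=-t-M\,\mathbb E\{(z-\xi(0))/M\}$, where braces denote the fractional part. Then
$$\Big|M\,\mathbb E\big\lfloor (z-\xi(x))/M\big\rfloor-(z-w\cdot x+\gamma(z))\Big|\le a.$$
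Approximate the finitely many probabilities of $\xi$ by rationals. We may then assume that $\xi$ is uniform on a list $\xi_1,\dots,\xi_{dN}$, with the errors $\frac12$ and $a$ replaced by $1$ and $2a$.

Merge the $dN$ chains $(\xi_i+jM)_{j\in\mathbb Z}$, each of order one. The result $S$ has counting function $\sum_i\lfloor(z-\xi_i(x))/M\rfloor$. By Lemma 4, $|S|\le\sum_iF(\xi_i)$.

The $d$ subchains $(S_{dj+r})_{j\in\mathbb Z}$, $0\le r<d$, have order $N$, and their costs sum to $|S|$. Let $P$ be the cheapest. Its counting function is $\lfloor(I_S-r)/d\rfloor$, which is within $2$ of $I_S/d$. This gives (4). ∎

## 4. The gain at one scale

We first show that many well-separated, nearly optimal profiles force strict concavity in $\tau$.

**Lemma 7.** *Fix $u\in U$, $\tau$ and $B$. Let $\xi$ be a finitely valued random profile with $\|\xi-\ell_u\|_\infty\le B$, and let $\tilde\xi$ be an independent copy. Uniformly in the law of $\xi$,*
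$$2\,\mathbb EF_{\tau,n}(\xi)\ge n^2\big(\sigma_0(u)+\sigma_{2\tau}(u)\big)-\log\mathbb Ee^{-\frac\tau2\|\xi-\tilde\xi\|^2}-o(n^2).$$

*Proof.* Let $0<\varepsilon<\tau$ and $t=2\tau-\varepsilon$. Write $\xi'=\ell_u+\frac{2\tau}t(\xi-\ell_u)$. Define vectors in $\ell^2(\mathbb Z^{\Lambda_n})$ by
$$\psi(h)=e^{-\frac12(H_n(h)+\varepsilon\|h-\ell_u\|^2)},\qquad\psi_\xi(h)=e^{-\frac12(H_n(h)+t\|h-\xi'\|^2)}.$$
Completing squares gives
$$\langle\psi,\psi_\xi\rangle=\exp\Big(-F_{\tau,n}(\xi)-\tfrac{\tau\varepsilon}t\|\xi-\ell_u\|^2\Big),$$
$$\langle\psi_\xi,\psi_{\tilde\xi}\rangle=\exp\Big(-F_{t,n}\big(\tfrac{\xi'+\tilde\xi'}2\big)-\tfrac{\tau^2}t\|\xi-\tilde\xi\|^2\Big).$$
Note that $\tau\le t\le2\tau$. By Jensen, Cauchy–Schwarz and Lemma 2,
$$\begin{aligned}e^{-2\mathbb EF_{\tau,n}(\xi)-2\varepsilon B^2n^2}&\le\langle\psi,\mathbb E\psi_\xi\rangle^2\le e^{-F_{\varepsilon,n}(\ell_u)}\,\mathbb E\langle\psi_\xi,\psi_{\tilde\xi}\rangle\\&\le e^{-n^2(\sigma_\varepsilon(u)+\sigma_t(u))+o(n^2)}\,\mathbb Ee^{-\frac\tau2\|\xi-\tilde\xi\|^2}.\end{aligned}$$
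Let $n\to\infty$ and then $\varepsilon\downarrow0$. By concavity, $\sigma_t(u)\to\sigma_{2\tau}(u)$. ∎

Write $\delta_vf(u)=f(u+v)+f(u-v)-2f(u)$. Call a basis $b_1,b_2$ of $\mathbb R^2$ *unimodular* if its determinant is $1$.

**Proposition 8.** *Fix $u\in U\setminus\mathbb Q^2$, a unimodular basis $b_1,b_2$ and a rational $a>0$. For all sufficiently small $\tau$, with $\rho=64a^2\sqrt\tau$,*
$$2\tau\big(g_\tau(u)-g_{2\tau}(u)\big)+\frac12\sum_{i=1}^2\delta_{\rho b_i}\sigma_\tau(u)\ \ge\ 2^{-9}a^2\tau.\tag{5}$$

*Proof.* Write $a=M/N$. Apply Lemma 6 to the four slopes
$$w_1=u+\rho b_1,\quad w_2=u+\rho b_2,\quad w_3=u-\rho b_1,\quad w_4=u-\rho b_2 .$$
This gives chains $P^1,\dots,P^4$ and functions $\gamma_1,\dots,\gamma_4$. Let $S$ be the merge of all four chains, of order $4N$, and let $\bar\gamma$ be the average of the $\gamma_k$. By (4),
$$\Big|\tfrac a4I_S(x,z)-(z-u\cdot x+\bar\gamma(z))\Big|\le4a.\tag{6}$$
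In particular, $S_1,\dots,S_{4N+1}$ lie within a sup-distance of $\ell_u$ that does not depend on $n$.

For $i=1,2$, let $p_s^i(x)=I_{P^i}(x,S_s(x))$. A *cell* of layer $s$ is a nonempty level set of the pair $(p_s^1,p_s^2)$. Let $A_s$ contain each cell independently with probability $\frac12$, and put $\xi_s=S_s^{A_s}$.

*Step 1: the random profiles are cheap.* For $i=1,2$, view $S$ as the merge of $P^i$ with the merge of the other three chains. Lemma 4 gives
$$|S|+\sum_{s=1}^{4N}\sum_j\kappa_s(\{p_s^i<j\})\le\sum_{k=1}^4|P^k|.$$
Since $A_s$ and its complement have the same law,
$$2\,\mathbb EF(\xi_s)=F(S_s)+F(S_{s+1})+\mathbb E\kappa_s(A_s).$$
Bound the last term by Lemma 5, using the sets $\{p_s^i<j\}$ for $i=1,2$. Summing over $s$ gives $\sum_s\mathbb EF(\xi_s)\le\sum_k|P^k|$. Hence, by (4),
$$\frac1{4N}\sum_{s=1}^{4N}2\,\mathbb EF(\xi_s)\le\frac{n^2}2\sum_{k=1}^4\sigma_\tau(w_k)+2.\tag{7}$$

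*Step 2: the cells are small.* We claim that for small $\rho$, uniformly in $n$, every cell $\mathcal C$ of layer $s$ satisfies
$$\sum_{x\in\mathcal C}\eta_s(x)\le2^{12}a^3/\rho^2.\tag{8}$$
Since $\eta_s\le M$, the left side equals $\int_0^M|\mathcal C_z|\,dz$. Here $\mathcal C_z$ is the set of $x\in\mathcal C$ such that $[S_s(x),S_{s+1}(x))$ contains a point $z'\in z+M\mathbb Z$.

At such a point, $I_S(x,z')=s$, and $I_{P^1}(x,z')$ and $I_{P^2}(x,z')$ are the labels of the cell. By (6), $u\cdot x$ lies, modulo $M$, in an interval of length $8a$. Subtracting (6) from (4) shows that $\rho b_i\cdot x$ lies in an interval of length $16a$, for $i=1,2$. Because the $\gamma_k$ are $M$-periodic, these three intervals depend only on $z$, $s$ and the cell. Thus $\mathcal C_z$ lies in a parallelogram of fixed shape and of area $256a^2/\rho^2$.

Suppose that the first coordinate of $u$ is irrational; the other case is symmetric. By uniform equidistribution of irrational rotations, there is a $k_0$ with the following property. Any horizontal run of $k_0$ sites contains at most $12ak_0/M$ sites at which $u\cdot x$ lies in a given interval of length $8a$ modulo $M$.

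Partition $\mathbb Z^2$ into such runs. For small $\rho$, the runs meeting the parallelogram contain at most $\frac43\cdot256a^2/\rho^2$ sites. So $|\mathcal C_z|\le2^{12}a^3/(M\rho^2)$, which proves (8).

*Step 3: the random profiles are well separated.* Put
$$y_{\mathcal C}=\tau\sum_{x\in\mathcal C}\eta_s(x)\min(\eta_s(x),a).$$
Then $y_{\mathcal C}\le\tau\|\eta_s\mathbf 1_{\mathcal C}\|^2$. Also $y_{\mathcal C}\le1$, by (8) and the choice of $\rho$. For $y\in[0,1]$ we have $\frac12(1+e^{-y/2})\le e^{-y/8}$. Independence of the cells therefore gives
$$-\log\mathbb Ee^{-\frac\tau2\|\xi_s-\tilde\xi_s\|^2}\ge\frac\tau8\sum_{x\in\Lambda_n}\eta_s(x)\min(\eta_s(x),a).$$

At each site, $\sum_{s=1}^{4N}\eta_s(x)=M=Na$, and the terms smaller than $a/8$ contribute at most $Na/2$. Hence $\sum_s\eta_s(x)\min(\eta_s(x),a)\ge Na^2/16$, and
$$\frac1{4N}\sum_{s=1}^{4N}-\log\mathbb Ee^{-\frac\tau2\|\xi_s-\tilde\xi_s\|^2}\ge2^{-9}a^2\tau n^2.\tag{9}$$

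*Conclusion.* Apply Lemma 7 to each $\xi_s$, average over $s$, and use (7) and (9). Letting $n\to\infty$ gives
$$\frac12\sum_{k=1}^4\sigma_\tau(w_k)\ge\sigma_0(u)+\sigma_{2\tau}(u)+2^{-9}a^2\tau.$$
This is (5), because $2\sigma_\tau-\sigma_0-\sigma_{2\tau}=2\tau(g_\tau-g_{2\tau})$. ∎

## 5. Summing over scales

Inequality (5) involves the curvature of $\sigma_\tau$, whereas we control that of $\sigma_0$. The next lemma compares the two at most scales. Put $L=2^{15}$.

**Lemma 9.** *Let $f$ and $f_j\ge f$, $j\geq 1$, be finite convex functions on an open interval, and let $K>0$.*

- *Call $t$ regular if some affine function $\lambda$ satisfies $0\le f(s)-\lambda(s)\le K(s-t)^2$ for all $s$ near $t$.*
- *Call $t$ $(j,J)$-bad if $f_j(t)-f(t)\le J^24^{-j}$ and $\delta_{2^{-j}}f_j(t)>LK4^{-j}$.*

*For almost every regular $t$ and all sufficiently large powers of two $J$, the point $t$ is $(j,J)$-bad for at most $J/4$ indices $j\in(J,2J]$.*

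*Proof.* Fix $r>0$ and a unit interval with integer endpoints. It suffices to treat the set $E$ of points $t$ in that interval for which the regularity inequality holds on all of $[t-r,t+r]$.

Let $m=\lceil\sqrt J\rceil$ and $T=2^m$. Take $J$ so large that $J^2\le KT^2$, $T2^{-J}\le r$ and $T\ge2^7$. Fix $j\in(J,2J]$ and put $\rho=2^{-j}$. *Mark* a dyadic interval of length $\rho$ if it contains a $(j,J)$-bad point of $E$.

We claim that a dyadic interval $Q$ of length $T\rho$ contains at most $T/8$ marked intervals. Choose bad points $t_1<\dots<t_k$ of $E$ from every third marked interval in $Q$. They are at least $2\rho$ apart, and $Q$ contains at most $3k$ marked intervals. We may assume $k\ge3$.

Let $\lambda$ be the affine function attached to $t_1$, and put $\varphi=f_j-\lambda$. This function is convex and nonnegative, and
$$\varphi(t_i)\le KT^2\rho^2+J^2\rho^2\le2KT^2\rho^2.$$
We have $\delta_\rho\varphi(t)=\int(\rho-|s-t|)_+\,\varphi''(ds)$. So the measure $\varphi''$ gives mass at least $LK\rho$ to each of the disjoint intervals $(t_i-\rho,t_i+\rho)$. Consequently
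$$\begin{aligned}4KT^2\rho^2&\ge\varphi(t_1)+\varphi(t_k)-2\varphi\big(\tfrac{t_1+t_k}2\big)=\int_{t_1}^{t_k}\min(s-t_1,t_k-s)\,\varphi''(ds)\\&\ge LK\rho^2\sum_{i=2}^{k-1}\big(2\min(i-1,k-i)-1\big)\ge\tfrac12LK\rho^2(k-2)^2.\end{aligned}$$
Thus $3k\le6+3T/64\le T/8$, proving the claim.

Now regard the unit interval as a probability space with its dyadic filtration $(\mathcal D_j)$. Let $X_j$ be the indicator of the union of the marked intervals at level $j$. It is $\mathcal D_j$-measurable, and $\mathbb E[X_j\mid\mathcal D_{j-m}]\le\frac18$.

The variables $X_j-\mathbb E[X_j\mid\mathcal D_{j-m}]$ are bounded by $1$, and they are orthogonal when their indices differ by at least $m$. Chebyshev's inequality gives
$$\mathbb P\Big(\sum_{J<j\le2J}X_j>J/4\Big)\le\frac{2mJ}{(J/8)^2}=O(J^{-1/2}).$$
This is summable over powers of two, and the Borel–Cantelli lemma finishes the proof. ∎

**Proof of Theorem 3.** Fix a rational $K>0$ and a basis $b_1,b_2$ from a countable dense set of unimodular bases. Choose a rational $a>0$ with
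$$2^{-23}\le LKa^2\le2^{-22}.$$
Put $\tau_j=2^{-12}a^{-4}4^{-j}$, so that $\rho=2^{-j}$ in Proposition 8.

Apply Lemma 9 with $f=\sigma_0$ and $f_j=\sigma_{\tau_j}$ on each line $t\mapsto v+tb_i$. All sets involved are Borel. By Fubini's theorem, the conclusion holds in both directions at almost every $u$ that is regular in both directions. Take such a $u\notin\mathbb Q^2$ and a large power of two $J$. We show that
$$g_{\tau_{2J}}(u)\ge2^{-50}J/K.\tag{10}$$

Suppose first that $\sigma_{\tau_j}(u)-\sigma_0(u)>J^24^{-j}$ for some $j\in(J,2J]$. Then $g_{\tau_{2J}}(u)\ge2^{12}a^4J^2$, and (10) holds for large $J$.

Otherwise, at least $J/2$ indices $j\in(J,2J]$ satisfy
$$\delta_{2^{-j}b_i}\sigma_{\tau_j}(u)\le LK4^{-j}\le2^{-10}a^2\tau_j\qquad(i=1,2).$$
For each of them, (5) gives
$$g_{\tau_j}(u)-g_{\tau_{j-1}}(u)\ge g_{\tau_j}(u)-g_{2\tau_j}(u)\ge2^{-11}a^2\ge2^{-49}/K.$$
All other increments are nonnegative, so (10) follows.

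For $\tau_{4J}<\tau\le\tau_{2J}$ and large $J$, we have $\log(1/\tau)\le8J$. Hence
$$\liminf_{\tau\downarrow0} g_\tau(u)/\log(1/\tau)\ge2^{-53}/K.$$

Finally, discard the countably many null sets above, and let $\sigma_0$ have a second-order expansion at $u$. Take any rational $K>\sqrt{\det D^2\sigma_0(u)}$. Rescaling an eigenbasis gives a unimodular basis with $D^2\sigma_0(u)(b_i,b_i)<K$ for $i=1,2$. By density, we may take it in our countable set. Then $u$ is regular in both directions. Let $K$ decrease to $\sqrt{\det D^2\sigma_0(u)}$. ∎

## 6. From confinement to variance

Fix $u\in U$. Constants $C$ may depend on the potential, on $u$ and on the equilibrium state, but not on $n$, $R$ or $\tau$.

Let $r=\max_{e\in\mathcal B}\|e\|_\infty$ and $q=n+r$. No bond meets two distinct boxes $y+\Lambda_n$ whose corners $y$ are congruent modulo $q$. Note that $|d_n(u)|\le C$: the upper bound comes from the single configuration $\lfloor\ell_u+\theta\rfloor$, and the lower bound from a spanning forest as in (1). Put
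$$W_n(\phi)=\sum_{x\in\Lambda_n}\operatorname{Var}_{\mu_n^\phi}(h_x).$$

### 6.1 A lower bound on free energies

Let $T_R$ be the set of $y$ such that the $r$-neighbourhood of $y+\Lambda_n$ in the sup norm lies in $\Lambda_R$. Any random $h$ on $\Lambda_R$ with finite mean energy satisfies
$$\mathbb EH_R-\mathrm{Ent}(\nabla h)\ge q^{-2}\sum_{y\in T_R}\mathbb E\Psi_n(h(y+\cdot))-C(R^2/n+nR).\tag{11}$$

To see this, fix a residue class modulo $q$, and remove from $\Lambda_R$ the boxes whose corners $y\in T_R$ lie in that class. The remainder $D$ is connected, contains $0$, and has at most $C(R^2/n+nR)$ sites. Normalise $h_0=0$. The entropy is at most $\mathrm{Ent}(h|_D)$ plus the conditional entropies of the boxes given $h|_D$. Apply the Gibbs inequality in each box, and in $D$ together with (1). Averaging over the $q^2$ classes gives (11).

We deduce that
$$\sigma_\tau(u)\ge d_n(u)-C/n\qquad\text{for all }\tau>0.\tag{12}$$

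The function $\Psi_n$ is submodular and invariant under adding constants. Its convex extension from §1.4 equals $n^2d_n(u)$ at $\ell_u$, and it is finite near $\ell_u$ because $u\in U$. A supporting hyperplane gives a linear form $\lambda$, vanishing on constants, with
$$\Psi_n(\phi)\ge n^2d_n(u)+\lambda(\phi-\ell_u).\tag{13}$$

Lemma 6 with $M=N=1$ provides a profile $\xi$ on $\Lambda_R$ with $\|\xi-\ell_u\|_\infty\le C$ and $F_{\tau,R}(\xi)\le R^2\sigma_\tau(u)+1$. Let $h$ have the Gibbs law associated with $F_{\tau,R}(\xi)$. We have
$$\mathrm{Ent}(h)\le\mathrm{Ent}(\nabla h)+\mathrm{Ent}(h_0),\qquad \mathrm{Ent}(h_0)\le\tfrac\tau2\mathbb E(h_0-\xi_0)^2+C_\tau.$$
Therefore
$$R^2\sigma_\tau(u)+1\ge\mathbb EH_R-\mathrm{Ent}(\nabla h)+\tfrac\tau2\mathbb E\|h-\xi\|^2-C_\tau.\tag{14}$$
By (1), this implies $\mathbb E\|h-\ell_u\|^2=O_\tau(R^2)$.

Since $\lambda$ vanishes on constants, the sum $\sum_{y\in T_R}\lambda(h(y+\cdot)-\ell_u)$ telescopes to a combination of $O_n(R)$ values of $h-\ell_u$, with coefficients $O_n(1)$. By Cauchy–Schwarz, its expectation is $O_{\tau,n}(R^{3/2})$. Combining (11), (13) and (14), and letting $R\to\infty$, proves (12).

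### 6.2 An upper bound on $\sigma_\tau$

Let $h$ be either $\lfloor\ell_u+\theta\rfloor$, with $\theta$ uniform in $[0,1)$, or a sample, normalised by $h_0=0$, from a translation-invariant gradient Gibbs measure of slope $u$ and finite mean energy. In both cases $\nabla h$ is translation-invariant with slope $u$. We claim that
$$\sigma_\tau(u)\le q^{-2}\,\mathbb E\big[\Psi_n(h)+\tau W_n(h)\big]+C/n.\tag{15}$$

Obtain $h'$ from $h$ by resampling the boxes $y+\Lambda_n$, $y\in q\mathbb Z^2$, independently from their Dirichlet measures. Let $\xi=\mathbb E[h'\mid h]$, and let $R$ be a multiple of $q$. Apply the Gibbs inequality to the conditional law of $h'$ on $\Lambda_R$, and take expectations. Bonds that meet no box have density $O(1/n)$, so
$$\mathbb EF_{\tau,R}(\xi)\le R^2q^{-2}\,\mathbb E\big[\Psi_n(h)+\tau W_n(h)\big]+CR^2/n.$$
By Jensen's inequality, the left side is at least $\Gamma_{\tau,R}(\mathbb E\xi)$. The function $\mathbb E\xi-\ell_u$ is periodic, hence bounded. Lemma 2 now gives (15).

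### 6.3 Proof of Theorem 1

**Part (b).** Take $h=\lfloor\ell_u+\theta\rfloor$ in (15). Letting $\tau\downarrow0$ in (12) and (15) shows that $|d_n(u)-\sigma_0(u)|\le C/n$. Thus $\sigma$ exists and equals the convex function $\sigma_0$. Taking $\tau=1/n$ in (15) then gives
$$n^{-2}\int_0^1W_n(\lfloor\ell_u+\theta\rfloor)\,d\theta\ge g_{1/n}(u)-C.$$

Let $h^\theta$ have the Dirichlet law with boundary values $\lfloor\ell_u+\theta\rfloor$. By stochastic monotonicity, the quantile coupling at a site $x$ satisfies $h^0_x\le h^\theta_x\le h^0_x+1$. So $\operatorname{Var}(h^\theta_x)\le2\operatorname{Var}(h^0_x)+2$. Theorem 3 now proves (b), with $c=2^{-54}$.

**Part (a).** Take the field $h'$ built in §6.2 from $\lfloor\ell_u+\theta\rfloor$, and translate it by a uniform element of $\Lambda_q$. Its gradient is translation-invariant with slope $u$. Conditioning on $\theta$ and on the translation can only decrease the entropy, so its specific free energy is at most $d_n(u)+C/n$.

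Hence every equilibrium state of slope $u$ has $\mathrm{SFE}\le\sigma(u)$, and in particular finite mean energy. For such a state, (11) gives $q^{-2}\mathbb E\Psi_n(h)\le\sigma(u)+C/n$. Then (15) with $\tau=1/n$ yields
$$n^{-2}\,\mathbb EW_n(h)\ge g_{1/n}(u)-C.$$

Let $\|x\|_\infty=n$. For every $y\in\Lambda_n$, the site $y+x$ lies outside $\Lambda_n$. Translation invariance and the Gibbs property give
$$\operatorname{Var}(h_x-h_0)=\operatorname{Var}(h_{y+x}-h_y)\ge\mathbb E\operatorname{Var}_{\mu_n^h}(h_y).$$
Averaging over $y\in\Lambda_n$, we obtain
$$\operatorname{Var}(h_x-h_0)\ge g_{1/\|x\|_\infty}(u)-C.$$
Theorem 3 completes the proof. ∎
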